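\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\eqref}

\begin{document}

\title[The Degasperis--Procesi equation]{Wave breaking and peakon resolution\\ for the Degasperis--Procesi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Degasperis--Procesi equation is considered on the line. We show that a classical solution breaks in finite time if and only if its momentum is positive at some point and negative at some point to the right of it. Every other solution with integrable momentum converges to a train of peakons. Their speeds are the reciprocals of the zeros of the perturbation determinant of the third order Lax operator, and their positions are found explicitly. The proof rests on the Wronskian representation of this determinant and uses no inverse spectral theory.
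\end{abstract}

\maketitle

\section{Introduction}

{\bf 1.1.}
The Degasperis--Procesi equation \cite{DP}
\begin{equation}
m_t+um_x+3u_xm=0,\qquad m=u-u_{xx},
\label{DP}
\end{equation}
differs from the Camassa--Holm equation only by the coefficient $3$ in place of $2$. Both equations are integrable, and both have the peaked solitary waves $ce^{-|x-ct|}$, called peakons. Their spectral problems are, however, of a different nature. For the Camassa--Holm equation it is a self-adjoint string. For \e{DP} it is the non-self-adjoint third order equation
\begin{equation}
\psi'-\psi'''=zm\psi
\label{Lax}
\end{equation}
found by A.~Degasperis, D.~D.~Holm and A.~N.~W.~Hone \cite{DHH}.

The fate of a Camassa--Holm wave is well understood. H.~P.~McKean \cite{M1} showed that it breaks exactly when some positive momentum $m$ lies to the left of some negative momentum; a direct proof is given in \cite{JNZ}. His conjecture \cite{M2} that solutions resolve into trains of peakons was proved by J.~Eckhardt and G.~Teschl \cite{ET}.

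Our aim is to establish both statements for equation \e{DP}. To our knowledge, both have been open. Y.~Liu and Z.~Yin \cite{LY} proved global existence under McKean's sign condition, but breaking was known only under additional hypotheses, for example, when $m$ changes sign just once, from plus to minus \cite{Z,LY}. The resolution into peakons was observed numerically in \cite{HS}. It was proved by H.~Lundmark and J.~Szmigielski \cite{LS} for solutions which consist of finitely many positive peakons from the outset; see \cite{SZ} for collisions. L.~Molinet \cite{Mo} proved the asymptotic stability of a peakon in the class where $m$ is a nonnegative measure.

\medskip

{\bf 1.2.}
We always suppose that the initial value $u_0$ is real and belongs to $H^3(\R)$. Then $m_0=u_0-u_0''$ is continuous. The sign condition mentioned above reads
\begin{equation}
m_0\le0\ \text{ on }(-\infty,\xi_0),\quad m_0\ge0\ \text{ on }(\xi_0,\infty)\quad\text{for some }\xi_0\in[-\infty,\infty].
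\label{S}
\end{equation}
It fails if and only if $m_0(\xi)>0>m_0(\xi')$ for some $\xi<\xi'$. Our first result (Theorem~\ref{break}) is that {\it the solution is global if and only if condition \e{S} holds}.

To describe the global solutions, put $\mu=m/2$, $d\mu=\mu\,dx$, and define for $\mu\in L^1(\R)$ the entire function
\begin{equation}
D(z;\mu)=1+\sum_{k=1}^\infty(-z)^k\int_{y_1<\dots<y_k}\ \prod_{j=1}^{k-1}\big(1-e^{y_j-y_{j+1}}\big)^2\,d\mu(y_1)\cdots d\mu(y_k).
\label{D}
\end{equation}
This is the perturbation determinant of equation \e{Lax}. For finitely many peakons its coefficients are the constants of motion of \cite{LS}.

Suppose that $m_0\in L^1(\R)$ and that \e{S} holds. Our main result (Theorem~\ref{main}) is that the zeros $z_n$ of $D(z;m_0/2)$ are real and simple, the numbers $c_n=1/z_n$ are absolutely summable, and
\begin{equation}
\lim_{t\to\infty}\Big\|u(t,\cdot)-\sum_n c_ne^{-|\,\cdot\,-c_nt-x_n|}\Big\|_{W^{1,p}(\R)}=0,\qquad 1\le p<\infty.
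\label{res}
\end{equation}
No smallness is assumed. Since $p=1$ is allowed, nothing is left outside the peakons, even in the sense of mass. If $m_0\not\equiv0$ has constant sign, then \e{D} is not a polynomial and the train is infinite.

The shifts $x_n$ are explicit. Let $\psi(x,z)$ and $\chi(x,z)$ be the solutions of \e{Lax} which behave as $e^x$ at $-\infty$ and as $e^{-x}$ at $+\infty$, respectively. For $m=m_0$ there are numbers $b_n$ such that
\begin{equation}
\psi'(x,z_n)\chi(x,z_n)-\psi(x,z_n)\chi'(x,z_n)=b_n\,\chi(x,-z_n).
\label{bn}
\end{equation}
If $c_n>0$, then $b_n\ne0$ and
\begin{equation}
x_n=\ln\frac{|b_n|}{2}+\sum_{c_k>c_n}\ln\frac{c_k-c_n}{c_k+c_n}-\sum_{c_k<c_n}\ln\Big(1-\frac{c_k}{c_n}\Big).
\label{xn}
\end{equation}
The case $c_n<0$ reduces to this one by the symmetry
\begin{equation}
u(t,x)\mapsto-u(t,-x).
\label{sym}
\end{equation}
It preserves \e{DP} and \e{S}, replaces $D(z)$ by $D(-z)$, and changes the signs of all $c_n$ and $x_n$.

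\medskip

{\bf 1.3.}
We start from the idea of J.~\"Ostensson and D.~R.~Yafaev \cite{OY}. For an equation of any order, the perturbation determinant is a Wronskian of solutions normalized at the two infinities, and its variation is given by products of solutions of the direct and dual problems. We apply this to the momentum cut off at a variable point $x$. The truncated determinant is then a component of the solution $\psi(x,z)$, and the Lax pair gives a local conservation law for it. Combining this law with conservation of mass, we obtain a decreasing functional which forces the momentum to concentrate at distant points. The determinant then factorizes, which identifies the speeds. A second Wronskian identity, \e{bn}, identifies the positions.

Sections~2 and 3 contain the necessary facts about equation \e{Lax} and about the time evolution of its solutions. The decreasing functional is constructed in Section~4, and relation \e{res} is proved in Section~5. Section~6 is devoted to wave breaking. Its argument is elementary and depends on subs.~3.1 only.

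\medskip

{\bf 1.4.}
The proof in \cite{ET} relies on the inverse spectral theory of strings. We do not know of such a theory for \e{Lax} with a general coefficient of variable sign. Here even the reality of the spectrum is deduced from the dynamics. The Riemann--Hilbert method of \cite{BS} concerns a different problem, where $m$ is positive and tends to a positive constant at infinity.

Identities between determinants and Wronskians for first order systems were also obtained in \cite{GLM}. Local conservation laws for perturbation determinants are a basic tool of R.~Killip and M.~Vi\c{s}an \cite{KV}; see \cite{CS} for a recent use of such determinants for the Boussinesq equation. The functional of Section~4 is modelled on the interaction potentials of J.~Glimm \cite{Gl} and J.-M.~Bony \cite{Bo}. We do not consider the continuation of solutions past breaking.

\section{Truncated determinants}

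In this section $\mu=m/2$ is a real continuous integrable function. We write $\|\mu\|$ for its $L^1$-norm, $\mu_X$ for its restriction to a set $X$, and $\mu(X)=\int_Xd\mu$.

\medskip

{\bf 2.1.}
The Volterra equation
\begin{equation}
f(x,z)=1-z\int_{-\infty}^x(1-e^{y-x})^2f(y,z)\,d\mu(y)
\label{Vol}
\end{equation}
has a unique bounded solution, and $|f|\le e^{|z|\|\mu\|}$. Put
\begin{equation}
\alpha=1-z\int_{-\infty}^xf\,d\mu,\quad
\beta=2z\int_{-\infty}^xe^{y-x}f\,d\mu,\quad
\gamma=-z\int_{-\infty}^xe^{2(y-x)}f\,d\mu .
\label{abc}
\end{equation}
Then $f=\alpha+\beta+\gamma$ and
\begin{equation}
\alpha'=-z\mu f,\qquad \beta'=-\beta+2z\mu f,\qquad \gamma'=-2\gamma-z\mu f.
\label{sys}
\end{equation}
The substitution
\begin{equation}
(\psi,\psi',\psi'')=e^x(\alpha+\beta+\gamma,\ \alpha-\gamma,\ \alpha+\gamma)
\label{sub}
\end{equation}
transforms system \e{sys} into equation \e{Lax}. Thus $\psi=e^xf$ is the solution of subs.~1.2. A solution of \e{Lax} which is $o(e^x)$ at $-\infty$ together with two derivatives gives a bounded solution of the homogeneous Volterra equation on a left half-line, and so it is zero.

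Iterating \e{Vol}, we find that
\begin{equation}
\alpha(x,z)=D(z;\mu_{(-\infty,x)}).
\label{trunc}
\end{equation}
In particular, $\alpha\to D(z;\mu)$ and $\beta,\gamma\to0$ as $x\to+\infty$.

Let us explain why \e{D} is a perturbation determinant. The function $K$ equal to $e^x$ for $x\le0$ and to $2-e^{-x}$ for $x\ge0$ satisfies $K'-K'''=2\delta$. For $y_1<\dots<y_k$, the matrix $\{K(y_i-y_j)\}$ is similar to $\{1-T_{ij}\}$, where $T_{ij}=(1-e^{y_j-y_i})^2$ for $i>j$ and $T_{ij}=0$ otherwise. Subtracting the first row from the others, we see that its determinant is $\prod T_{j+1,j}$. So \e{D} is the Fredholm series of the kernel $K(x-y)\mu(y)$.

\medskip

{\bf 2.2.}
Let $\tilde f$ solve the mirror image of \e{Vol}, with the integral over $(x,\infty)$ and the kernel $(1-e^{x-y})^2$. The function $\varphi=e^{-x}\tilde f$ satisfies the dual equation, which is \e{Lax} with $-z$ in place of $z$. Hence $\chi(x,z)=\varphi(x,-z)$.

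If $g$ solves the dual equation and $h$ solves \e{Lax}, then
\[
\langle g,h\rangle=gh''-g'h'+(g''-g)h
\]
does not depend on $x$. This pairing of two three-dimensional spaces is nondegenerate. Letting $x\to+\infty$, we get
\begin{equation}
\langle\varphi,\psi\rangle=2D(z;\mu),\qquad\langle\varphi,\chi\rangle=0 .
\label{pair}
\end{equation}
For two solutions $h_1,h_2$ of \e{Lax}, put $\omega=h_1'h_2-h_1h_2'$. Then
\begin{equation}
\omega'=h_1''h_2-h_1h_2'',\qquad \omega''-\omega=h_1''h_2'-h_1'h_2''.
\label{om}
\end{equation}
It follows that $\omega$ solves the dual equation and that $\langle\omega,h\rangle$ is the Wronskian of $h_2,h_1,h$. If $h_2=\chi$ and $h_1$ is any solution behaving as $1$ at $+\infty$, then $\omega=\varphi$. Thus the first relation \e{pair} is the Wronskian representation of \cite{OY} for our equation.

\begin{lemma}\label{dual}
If $D(z;\mu)=0$, then $\psi'\chi-\psi\chi'=b\varphi$ for some number $b$. Moreover, for all $z$ and all bounded functions $h$,
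\begin{equation}
\frac{d}{d\tau}D\big(z;(1+\tau h)\mu\big)\Big|_{\tau=0}=-z\int h\,\varphi\,\psi\,d\mu .
\label{var}
\end{equation}
\end{lemma}

\begin{proof}
If $\psi$ and $\chi$ are proportional, we take $b=0$. Otherwise their common annihilator is one-dimensional. It contains $\psi'\chi-\psi\chi'$ and, by \e{pair}, the nonzero solution $\varphi$.

Differentiation of \e{D} marks one of the points $y_j$. The sums over the points to its left and to its right are $f(y_j,z)$ and $\tilde f(y_j,z)$, and $f\tilde f=\psi\varphi$.
\end{proof}

\medskip

{\bf 2.3.}
Consider a locally finite partition of $\R$ into intervals of length at most $1$, which we call cells. Put $\eta(x,y)=|x-y|$ if $x$ and $y$ lie in the same cell, and $\eta(x,y)=e^{-|x-y|}$ otherwise. The number
\begin{equation}
\varepsilon=\iint\eta(x,y)\,d|\mu|(x)\,d|\mu|(y)
\label{eps}
\end{equation}
is small if the mass of each cell is concentrated and different cells hardly interact.

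\begin{lemma}\label{fact}
If $Y$ is a union of cells $X$, then
\[
\Big|D(z;\mu_Y)-\prod_{X\subset Y}\big(1-z\mu(X)\big)\Big|\le\varepsilon|z|^2e^{|z|\|\mu\|}.
\]
\end{lemma}

\begin{proof}
The product is given by series \e{D} for $\mu_Y$ in which $(1-e^{y_j-y_{j+1}})^2$ is replaced by $0$ if $y_j,y_{j+1}$ lie in the same cell and by $1$ otherwise. This changes the factor by at most $2\eta(y_j,y_{j+1})$. All factors lie in $[0,1]$, so the integrand changes by at most $2\sum_{i<j}\eta(y_i,y_j)$. Hence the $k$th coefficient, $k\ge2$, changes by at most $\varepsilon\|\mu\|^{k-2}/(k-2)!$.
\end{proof}

\begin{lemma}\label{type}
If $\mu\le0$ is integrable, then $\ln D(\lambda;\mu)=o(\lambda)$ as $\lambda\to+\infty$.
\end{lemma}

\begin{proof}
Split $\R$ into two half-lines and finitely many intervals of length at most $\delta$. All terms of \e{D} are nonnegative. Replacing by $1$ the factors which link different pieces, we bound $D(\lambda;\mu)$ by the product of the determinants of the pieces. A half-line of mass $w$ contributes at most $e^{\lambda w}$, and an interval of mass $w$ contributes at most $(1+\lambda w)e^{\lambda w\delta^2}$. So $\limsup\lambda^{-1}\ln D(\lambda;\mu)$ does not exceed $\delta^2\|\mu\|$ plus the mass of the half-lines. This is arbitrarily small.
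\end{proof}

\section{Time evolution}

{\bf 3.1.}
We use the following known facts; see \cite{Y,LY}.

\begin{proposition}\label{known}
For $u_0\in H^3(\R)$, equation \e{DP} has a unique maximal solution $u\in C([0,T);H^3)\cap C^1([0,T);H^2)$. It satisfies $\|u(t)\|_{L^2}\le2\|u_0\|_{L^2}$. If $T<\infty$, then $\liminf_{t\to T}\inf_xu_x(t,x)=-\infty$.
\end{proposition}

Define the characteristics $q(t,\xi)$ by $q_t=u(t,q)$, $q(0,\xi)=\xi$, and put $J=q_\xi>0$. Below the dot and $d/dt$ denote derivatives along characteristics, that is, at fixed $\xi$. We have
\begin{equation}
\dot J=u_xJ,\qquad m(t,q)J^3=m_0 .
\label{J}
\end{equation}
Thus $m$ keeps its sign along characteristics, and $d\mu=\frac12m_0J^{-2}d\xi$. Put
\begin{equation}
A=u-u_x=2\int_{-\infty}^xe^{y-x}d\mu(y),\qquad B=u+u_x=2\int_x^\infty e^{x-y}d\mu(y)
\label{AB}
\end{equation}
and
\[
P=P_l+P_r,\qquad P_l=\frac12\int_{-\infty}^xe^{y-x}u^2dy,\qquad P_r=\frac12\int_x^\infty e^{x-y}u^2dy .
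\]
Then $P_x=P_r-P_l$, and equation \e{DP} can be written as $u_t+(\frac12u^2+\frac32P)_x=0$. Consequently,
\begin{equation}
\dot u=\tfrac32(P_l-P_r),\qquad \frac{d}{dt}u_x=-u_x^2+\tfrac32u^2-\tfrac32P .
\label{char}
\end{equation}

Suppose that \e{S} holds, and let $\sigma(t)=q(t,\xi_0)$. By \e{AB}, $A\le0$ to the left of $\sigma$ and $B\ge0$ to the right of it. So $u_x\ge-|u|$. Since $\dot u$ is bounded, Proposition~\ref{known} gives $T=\infty$. This is the global existence theorem of \cite{LY}.

\medskip

{\bf 3.2.}
Now let $m_0\in L^1$. By \e{J}, $\|\mu(t)\|$ is locally bounded in $t$. The following statement is the Lax representation of \cite{DHH} for our solutions $\psi$ and $\chi$.

\begin{lemma}\label{evol}
For $z\ne0$, both $h=\psi$ and $h=\chi$ satisfy
\begin{equation}
\dot h=\frac{h-h''}{z}+u_xh,\qquad \frac{d}{dt}h'=uh,\qquad \frac{d}{dt}h''=uh'+u_x(h-h'').
\label{time}
\end{equation}
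\end{lemma}

\begin{proof}
Let $\mathbf h=(h,h',h'')^t$. Equations \e{Lax} and \e{time} mean that $\mathbf h_\xi=J\mathbf L\mathbf h$ and $\dot{\mathbf h}=\mathbf M\mathbf h$, where
\[
\mathbf L=\begin{pmatrix}0&1&0\\0&0&1\\-zm&1&0\end{pmatrix},\qquad
\mathbf M=\begin{pmatrix}z^{-1}+u_x&0&-z^{-1}\\u&0&0\\u_x&u&-u_x\end{pmatrix}.
\]
Multiplying the matrices and using \e{J}, we find that
\[
\mathbf M_x+\mathbf M\mathbf L-\mathbf L\mathbf M=u_x\begin{pmatrix}0&1&0\\0&0&1\\2zm&1&0\end{pmatrix}=J^{-1}\frac d{dt}(J\mathbf L).
\]
Take $h=\psi$. In the variable $\xi$, the kernel of \e{Vol} is continuously differentiable in $t$, and its derivative is bounded by a constant times $|m_0|$. So $\alpha,\beta,\gamma$ are differentiable in $t$, and their derivatives tend to zero as $\xi\to-\infty$. By the identity above, $\dot{\mathbf h}-\mathbf M\mathbf h$ solves the same equation in $\xi$ as $\mathbf h$. Since $u$ and $u_x$ vanish at infinity, it is $o(e^x)$ at $-\infty$. Hence it is zero. For $h=\chi$ we argue in the same way at $+\infty$.
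\end{proof}

According to \e{sub}, $2e^x\alpha=\psi'+\psi''$, $\psi-\psi''=e^x\beta$ and $\psi+\psi'=e^x(2\alpha+\beta)$. Adding the last two equations \e{time}, we get the conservation law for the truncated determinant. We write it together with its term of first order in $z$:
\begin{equation}
\dot\alpha=\tfrac12B\beta,\qquad \frac d{dt}\int_{-\infty}^{q}d\mu=-\tfrac12AB .
\label{cons}
\end{equation}
Letting $\xi\to+\infty$, we see that $D(z):=D(z;\mu(t))$ and $\mu(t,\R)$ do not depend on $t$.

Finally, let $D(z)=0$ and $\omega=\psi'\chi-\psi\chi'$. It follows from \e{time} and \e{om} that
\[
\dot\omega=u_x\omega+\omega''/z,\qquad \dot\varphi=u_x\varphi+(\varphi''-\varphi)/z .
\]
So the coefficient of Lemma~\ref{dual} satisfies $\dot b=b/z$. In the notation of \e{bn},
\begin{equation}
\psi'\chi-\psi\chi'=b_ne^{c_nt}\varphi\qquad\text{for }z=z_n\text{ and all }t.
\label{bt}
\end{equation}

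\section{Interaction estimate}

In this section and the next we assume that $m_0\in L^1$ and that \e{S} holds. We denote by $\mu_+$ and $\mu_-$ the positive and negative parts of $\mu=\mu_+-\mu_-$, and by $M$ the norm $\|\mu(0)\|$. If $\xi_0$ is infinite, all boundary terms at $\sigma$ are zero. The letters $C$ and $c$ stand for positive constants independent of $t$.

\medskip

{\bf 4.1.}
The interaction of the two parts is measured by
\[
E(t)=\iint e^{y-x}\,d\mu_-(y)\,d\mu_+(x)=-\tfrac14A(\sigma)B(\sigma)\ge0 .
\]
By \e{cons}, both $\|\mu_-\|$ and $\|\mu_+\|$ have derivative $-2E$. Therefore
\begin{equation}
\|\mu(t)\|\le M,\qquad |u|,\,|u_x|\le M,\qquad\int_0^\infty E(t)\,dt<\infty .
\label{M}
\end{equation}
Since $|\dot E|\le6ME$ by \e{J}, it also follows that $E(t)\to0$.

\medskip

{\bf 4.2.}
Next we consider the interaction within one part. Put $\nu=\mu_-$, take $z=1$, and let $x\le\sigma$. Then $f$ and $\alpha$ are nondecreasing in $x$ and lie in $[1,e^M]$. The mass $N(x)=\nu((-\infty,x))$ satisfies $\dot N=\frac12AB$. Define
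\[
Q(t)=\int_{-\infty}^{\sigma}\alpha\,dN\ge0 .
\]
We differentiate in the variable $\xi$ and integrate by parts. Using \e{cons} and $d\alpha=f\,d\nu$, we obtain
\begin{equation}
\dot Q=\alpha\dot N\big|_{\sigma}+\int_{-\infty}^\sigma(\dot\alpha\,dN-\dot N\,d\alpha)=-2\alpha(\sigma)E+\int_{-\infty}^\sigma BG\,d\nu ,
\label{Q}
\end{equation}
where
\[
G(x)=\tfrac12(\beta-Af)=\int_{-\infty}^xe^{y-x}\big(f(x)-f(y)\big)\,d\nu(y)\in[0,Me^M].
\]
By \e{AB},
\[
B(x)=-2\int_x^\sigma e^{x-y}d\nu(y)+e^{x-\sigma}B(\sigma).
\]
The second term contributes at most $2Me^ME$ to \e{Q}. Since $Q\ge0$ and $E$ is integrable, we conclude that
\begin{equation}
\int_0^\infty\mathcal I(t)\,dt<\infty,\qquad \mathcal I=\iint_{x<y}G(x)e^{x-y}\,d\nu(y)\,d\nu(x).
\label{Mor}
\end{equation}

\begin{proposition}\label{conc}
As $t\to\infty$,
\[
\Omega(t):=\sum_\pm\iint|x-y|e^{-|x-y|}\,d\mu_\pm(x)\,d\mu_\pm(y)\to0 .
\]
\end{proposition}

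\begin{proof}
In view of the symmetry \e{sym} it suffices to consider $\nu=\mu_-$. Call two intervals $X_1,X_2$ a $(\delta,R)$-pair if $X_2$ lies to the right of $X_1$ at distance at least $\delta$, and their union has diameter at most $R$. Let $y\in X_1$, $x\in X_2$, $x\le\sigma$. Equation \e{Vol} and the inequality $f\ge1$ give
\begin{align*}
f(x)-f(y)&\ge\int_{-\infty}^y\big((1-e^{s-x})^2-(1-e^{s-y})^2\big)\,d\nu(s)\\
&\ge e^{-2R}(1-e^{-\delta})^2\,\nu\big(X_1\cap(-\infty,y)\big).
\end{align*}
Hence $G\ge c\,\nu(X_1)^2$ on $X_2\cap(-\infty,\sigma)$, and
\begin{equation}
\mathcal I\ge c(\delta,R)\,\nu(X_1)^2\nu(X_2)^2 .
\label{low}
\end{equation}

During a time at most $1$, the flow $q$ carries a $(\delta,R)$-pair to an $(e^{-M}\delta,e^MR)$-pair, and changes the masses of the intervals by factors between $e^{-2M}$ and $e^{2M}$. So \e{Mor} and \e{low} imply that the supremum $s(t)$ of $\nu(X_1)\nu(X_2)$ over all $(\delta,R)$-pairs tends to zero, for any $\delta$ and $R$.

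Now divide $\R$ into intervals of length $\delta$, with masses $\nu_i$, and let $R>2\delta+1$. The region $2\delta<|x-y|<R-2\delta$ is covered by products of intervals forming $(\delta,R)$-pairs. Its contribution to $\Omega$ is at most
\[
s(t)^{1/2}\sum_{|i-j|\le R/\delta}(\nu_i\nu_j)^{1/2}\le C(\delta,R)M\,s(t)^{1/2}\to0 .
\]
The remaining region contributes at most $M^2\big(2\delta+(R-2\delta)e^{2\delta-R}\big)$, which is arbitrarily small.
\end{proof}

\section{Peakon resolution}

{\bf 5.1.}
Cut the line at $\sigma(t)$ and at the points of $\tau+\mathbb Z$, where $\tau\in[0,1)$. Two points at distance $d<1$ are separated by the lattice for a set of $\tau$ of measure $d$. So for points on the same side of $\sigma$, at any distance $d$, the average of $\eta$ over $\tau$ does not exceed $2de^{1-d}$. We can therefore choose $\tau=\tau(t)$ so that number \e{eps} satisfies
\begin{equation}
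\varepsilon(t)\le2e\,\Omega(t)+2E(t)\to0 .
\label{eps0}
\end{equation}
The function $\mu$ has constant sign in each cell $X$. Put $a_X=\mu(t,X)$, so that $\sum|a_X|\le M$. By Lemma~\ref{fact} and the conservation of the determinant,
\begin{equation}
\prod_X(1-a_Xz)\to D(z),\qquad t\to\infty,
\label{prod}
\end{equation}
uniformly on compact sets.

\begin{proposition}\label{zeros}
The zeros $z_n$ of $D$ are real and simple, and $\sum|z_n|^{-1}\le M$.
\end{proposition}

\begin{proof}
The first and last assertions follow from \e{prod} and the Hurwitz theorem.

Suppose that $z_n$ has multiplicity $k\ge2$. By Rolle's theorem, a nontrivial real solution of \e{Lax} has isolated zeros. Since $m_0$ is continuous and not identically zero, there is a real $h\in C_0^\infty(\R)$ for which derivative \e{var}, taken at $t=0$ and $z=z_n$, is not zero. For small real $\tau$ the function $D(z;(1+\tau h)m_0/2)$ then has $k$ zeros near $z_n$, of the form $z_n+(\kappa\tau)^{1/k}(1+o(1))$ with a real $\kappa\ne0$. For a suitable sign of $\tau$ some of them are not real. This is impossible, because $(1+\tau h)m_0$ again belongs to $H^1\cap L^1$ and satisfies \e{S}.
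\end{proof}

Thus, for every $n$ and large $t$, there is a cell $X_n(t)$ whose mass tends to $c_n=1/z_n$. If $\lambda>0$ differs from all $|z_n|$ and $t$ is large, the cells with $|a_X|>1/\lambda$ are exactly the $X_n(t)$ with $|z_n|<\lambda$.

\medskip

{\bf 5.2.}
Relation \e{prod} alone does not exclude that some mass spreads over many light cells. To rule this out we use \e{cons} once more. For $z=\lambda>0$ we have $B(\sigma)\ge0$ and $\beta(\sigma)\le0$. Hence $\alpha(\sigma,\lambda)=D(\lambda;-\mu_-(t))$ is nonincreasing in $t$. By Lemma~\ref{fact},
\[
\limsup_{t\to\infty}\prod_{a_X<0}(1+\lambda|a_X|)\le D(\lambda;-\mu_-(0)).
\]
Since $\ln(1+s)\ge s/2$ on $[0,1]$, it follows that
\[
\limsup_{t\to\infty}\sum_{-1/\lambda\le a_X<0}|a_X|\le\frac2\lambda\ln D(\lambda;-\mu_-(0)).
\]
The right-hand side tends to zero as $\lambda\to\infty$ by Lemma~\ref{type}. The positive cells are treated by the symmetry \e{sym}. Therefore
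\begin{equation}
\lim_{\lambda\to\infty}\ \limsup_{t\to\infty}\sum_{|a_X|\le1/\lambda}|a_X|=0 .
\label{tail}
\end{equation}
Together with \e{prod}, this gives $D(z)=\prod(1-c_nz)$.

Averaging over $X_n(t)$ with respect to $|\mu|$ and using \e{eps0}, we find a point $y_n(t)\in X_n(t)$ such that
\begin{equation}
\int\eta(x,y_n(t))\,d|\mu|(x)\le\frac{\varepsilon(t)}{|a_{X_n(t)}|}\to0 .
\label{yn}
\end{equation}
Recall that $u=\int e^{-|\,\cdot\,-x|}d\mu(x)$. The functions $e^{-|\,\cdot\,-x|}$ have a fixed norm in $W^{1,p}$, and
\[
\big\|e^{-|\,\cdot\,-x|}-e^{-|\,\cdot\,-y|}\big\|_{W^{1,p}}\le C|x-y|^{1/p}.
\]
By \e{yn} and H\"older's inequality, the contribution of $X_n(t)$ to $u$ is $c_ne^{-|\,\cdot\,-y_n(t)|}+o(1)$ in $W^{1,p}$. The light cells are controlled by \e{tail}. So \e{res} will follow if we show that, for each $n$,
\begin{equation}
y_n(t)-c_nt\to x_n .
\label{phase}
\end{equation}

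\medskip

{\bf 5.3.}
Fix $n$ and write $y=y_n(t)$. Let $\Pi_l(z)$ and $\Pi_r(z)$ be the products of $1-a_Xz$ over the cells lying to the left and to the right of $X_n(t)$. According to \e{abc} and \e{sub},
\begin{align*}
e^{-y}\psi(y)&=1-z\int_{-\infty}^y(1-e^{x-y})^2f\,d\mu(x),\\
e^{-y}\psi'(y)&=1-z\int_{-\infty}^y(1-e^{2(x-y)})f\,d\mu(x).
\end{align*}
Both weights differ by at most $2\eta(x,y)$ from the indicator function of the half-line to the left of $X_n(t)$. In view of \e{yn}, \e{trunc} and Lemma~\ref{fact}, both expressions equal $\Pi_l(z)+o(1)$. In the same way, $e^y\varphi(y,z)$ and $-e^y\varphi'(y,z)$ equal $\Pi_r(z)+o(1)$. Recalling that $\chi(y,z)=\varphi(y,-z)$ and evaluating \e{bt} at the point $y$, we get
\begin{equation}
2\,\Pi_l(z_n)\Pi_r(-z_n)+o(1)=b_ne^{c_nt-y_n(t)}\big(\Pi_r(z_n)+o(1)\big).
\label{key}
\end{equation}

All these products are bounded by $e^{|z_n|M}$. Moreover,
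\[
\Pi_l(z_n)\Pi_r(z_n)\to\prod_{k\ne n}(1-c_kz_n)\ne0,
\]
so that $\Pi_l(z_n)$ and $\Pi_r(z_n)$ stay away from zero. Suppose that $c_n>0$. Then $a_X\ge0$ to the right of $X_n(t)$, and hence $\Pi_r(-z_n)\ge1$. It follows from \e{key} that $b_n\ne0$ and $y_n(t)=c_nt+O(1)$. By \e{sym}, the last relation holds for $c_n<0$ as well.

Consequently, for any $k\neq n$ and large $t$, the cell $X_k(t)$ lies to the right of $X_n(t)$ if and only if $c_k>c_n$. Using \e{tail} again, we see that
\[
\Pi_l(z)\to\prod_{c_k<c_n}(1-c_kz),\qquad \Pi_r(z)\to\prod_{c_k>c_n}(1-c_kz).
\]
Substitution into \e{key} yields \e{phase} with the constant \e{xn}. We summarize what has been proved.

\begin{theorem}\label{main}
Let $u_0\in H^3(\R)$, and let $m_0\in L^1(\R)$ satisfy condition \e{S}. Then
\[
D(z;m_0/2)=\prod_n(1-c_nz),
\]
where the numbers $c_n$ are real, nonzero, distinct and absolutely summable. The solution of \e{DP} is global and has asymptotics \e{res} for every $p\in[1,\infty)$. The shifts $x_n$ are given by \e{xn} for $c_n>0$, and by the symmetry \e{sym} for $c_n<0$.
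\end{theorem}

\section{Wave breaking}

Here we suppose only that $u_0\in H^3(\R)$ and that $T=\infty$. We shall deduce condition \e{S}.

\medskip

{\bf 6.1.}
For the Camassa--Holm equation, the next statement is due to L.~Brandolese \cite{Br}.

\begin{lemma}\label{slope}
A global solution satisfies $u_x\ge-|u|$ for all $t\ge0$ and all $x$. Both $u$ and $u_x$ are bounded on $[0,\infty)\times\R$.
\end{lemma}

\begin{proof}
The function $F(t)=\sup_x\big(\min(u_x,0)^2-u^2\big)$ is continuous. Suppose that $F(t)>0$. Then the supremum is attained at a point $x$ where $u_x<0$. By \e{sym} we may assume that $u\ge0$ there, and write
\[
u=\sqrt F\sinh\theta,\qquad u_x=-\sqrt F\cosh\theta,\qquad\theta\ge0 .
\]
Since $u_x\ge-(u^2+F)^{1/2}$ everywhere, we have $u(x+s)\ge\sqrt F\sinh(\theta-s)$ for $s\ge0$. Therefore
\[
P_r(x)\ge\tfrac12Fe^{-\theta}\int_0^\theta e^s\sinh^2s\,ds .
\]
Equations \e{char} give, along the characteristic through $x$,
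\begin{align*}
\frac d{dt}(u_x^2-u^2)&=|u_x|(2u_x^2-3u^2)+3(|u_x|+u)P_r+3(|u_x|-u)P_l\\
&\ge F^{3/2}\Big(\cosh\theta\,(2-\sinh^2\theta)+\frac32\int_0^\theta e^s\sinh^2s\,ds\Big).
\end{align*}
The last bracket equals $2$ at $\theta=0$, and its derivative is $\frac32e^{-\theta}\sinh^2\theta\ge0$. So the lower right derivative of $F$ is at least $2F^{3/2}$, and $F$ becomes infinite in finite time. This contradiction proves the first assertion.

Let $U$ be the supremum of $|u|$ over $[0,t]\times\R$. By \e{char}, on this set $u_x\le U_1:=\max(\|u_0'\|_\infty,2U)$. This one-sided Lipschitz bound implies that $U^3\le3U_1\cdot4\|u_0\|_{L^2}^2$. Hence $U$ and $U_1$ are bounded uniformly in $t$, and $u_x\ge-U$.
\end{proof}

The inequality $u_x\ge-|u|$ has the following consequence. If $u(t,x)>0$, then $u(t,\cdot)>0$ to the right of $x$. If $u(t,x)<0$, then $u(t,\cdot)<0$ to the left of $x$.

\medskip

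{\bf 6.2.}
We next show that positive momentum cannot stay behind. Put
\[
I(t,\xi)=\int_{-\infty}^{q}e^xm\,dx=e^qA,\qquad S(t,\xi)=\int_{-\infty}^{q}e^{2x}m\,dx .
\]
Up to factors, these are the first Taylor coefficients of $\beta$ and $\gamma$. Integration by parts and Lemma~\ref{slope} give $|S|\le Ce^{2q}$. By \e{J},
\begin{equation}
\dot S=2\int_{-\infty}^qAe^{2x}m\,dx=2\int_{-\infty}^qII_x\,dx=I^2 .
\label{Sd}
\end{equation}
If $m_0>0$ on $[\xi,\xi']$, then the integral $\kappa$ of $m^{1/3}$ over $[q,q']=[q(t,\xi),q(t,\xi')]$ does not depend on $t$. H\"older's inequality yields
\begin{equation}
\begin{gathered}
\kappa^3\le(q'-q)^2\int_q^{q'}m\,dx,\qquad \kappa^3e^{q}\le4\big(I(\xi')-I(\xi)\big),\\
\kappa^3e^{2q}\le S(\xi')-S(\xi).
\end{gathered}
\label{Hol}
\end{equation}

\begin{proposition}\label{escape}
If $T=\infty$ and $m_0(\xi_*)>0$, then $q(t,\xi_*)\to+\infty$ as $t\to\infty$.
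\end{proposition}

\begin{proof}
Suppose the contrary. Choose $\xi_1<\xi_2<\xi_3<\xi_*$ so that $m_0>0$ on $[\xi_1,\xi_*]$, and put $q_j(t)=q(t,\xi_j)$, $\Delta(t)=[q_1(t),q_2(t)]$.

{\it Step 1. The interval $\Delta(t)$ remains short and moves to the left.}
For $\xi\le\xi_*$, the function $S(t,\xi)$ is nondecreasing in $t$ and bounded along a sequence of times tending to infinity. By \e{Sd}, $I(\cdot,\xi)\in L^2(0,\infty)$. The second inequality \e{Hol} for $[\xi_3,\xi_*]$ shows that $e^{2q_3}$ is integrable. Since $\dot q_3$ is bounded, $q_3\to-\infty$. Hence $S(t,\xi)\to0$ for $\xi\le\xi_3$, and
\[
-S(t,\xi)=\int_t^\infty I(s,\xi)^2ds\ge0,\qquad\xi\le\xi_3 .
\]
The function $S$ increases in $\xi$ on $[\xi_1,\xi_3]$. So the third and second inequalities \e{Hol} for $[\xi_2,\xi_3]$ give
\begin{equation}
\begin{gathered}
ce^{2q_2(t)}\le-S(t,\xi_2)\le-S(t,\xi_1)\le Ce^{2q_1(t)},\\
\int_t^\infty e^{2q_2(s)}ds\le-CS(t,\xi_2)\le Ce^{2q_2(t)} .
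\end{gathered}
\label{left}
\end{equation}
Thus the length of $\Delta(t)$ is bounded. The integral of $m=u-u_{xx}$ over $\Delta(t)$ is then bounded too. By the first inequality \e{Hol}, the image of any fixed subinterval of $[\xi_1,\xi_2]$ has length and mass bounded from below.

Take a function $0\le\rho\le1$ supported in $\Delta(t)$ and equal to $1$ on the image of the middle third of $[\xi_1,\xi_2]$, with $|\rho''|\le C$. Then
\begin{equation}
c\le\int\rho\,m\,dx=\int(\rho-\rho'')u\,dx\le C\|u(t)\|_{L^2(\Delta(t))}.
\label{L2}
\end{equation}
Note also that $J$ and $J^{-2}$, and therefore $\ln J$, are bounded in $L^1(\xi_1,\xi_2)$.

{\it Step 2. The function $u(t,q_2(t))$ has a zero in every sufficiently long time interval.}
If it is positive on $[t,t+\tau]$, then $q_2$ increases there, and $\tau\le C$ by \e{left}. If it is negative on $[t,t+\tau]$, then $u<0$ on $\Delta$ during this time. Putting $h=(\xi-\xi_1)(\xi_2-\xi)$, we find that
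\[
\frac d{dt}\int_{\xi_1}^{\xi_2}h'\ln J\,d\xi=\int_{\xi_1}^{\xi_2}h'u_x\,d\xi=\int_{\xi_1}^{\xi_2}h\,(m-u)J\,d\xi\ge c .
\]
The integral of $h'\ln J$ is bounded, so that again $\tau\le C$.

{\it Step 3. The contradiction.}
Choose times $t_k$ with $1\le t_{k+1}-t_k\le C$ such that $u(t_k,y_k)=0$ for $y_k=q_2(t_k)$. Then $u(t_k,\cdot)\le0$ to the left of $y_k$ and $u(t_k,\cdot)\ge0$ to the right of it. The flux $\mathcal F=\frac12u^2+\frac32P$ is nonnegative and bounded in $L^1(\R)$. By \e{L2}, $\mathcal F(t,y_k)\ge c$ for $t\in[t_k,t_k+1]$.

Fix a large $n$ and take $L=Cn$ so that $|y_k|\le L$ for $k\le n$. By averaging, there is a point $l\in[-2L,-L]$ such that $\int_0^{t_n}\mathcal F(s,l)\,ds\le C$. The function
\[
V(t,x)=\int_l^xu(t,y)\,dy-\int_0^t\mathcal F(s,l)\,ds
\]
satisfies $V_t=-\mathcal F$, and $V(t_k,\cdot)$ attains its minimum at $y_k$. Therefore
\[
V(t_{k+1},y_{k+1})\le V(t_{k+1},y_k)\le V(t_k,y_k)-c .
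\]
On the other hand, $|V(t_k,y_k)|\le C\sqrt n$ for $k\le n$ by the Schwarz inequality. Thus $c(n-1)\le C\sqrt n$, which is false for large $n$.
\end{proof}

By the symmetry \e{sym}, $m_0(\xi')<0$ implies that $q(t,\xi')\to-\infty$. Since $q$ is increasing in $\xi$, a global solution cannot have $m_0(\xi)>0>m_0(\xi')$ with $\xi<\xi'$. Combining this with subs.~3.1, we obtain the breaking criterion.

\begin{theorem}\label{break}
Let $u_0\in H^3(\R)$. The solution of \e{DP} has a finite lifespan $T$ if and only if $m_0(\xi)>0>m_0(\xi')$ for some $\xi<\xi'$. In this case $u$ remains bounded, while $\liminf_{t\to T}\inf_xu_x(t,x)=-\infty$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1987).

\bibitem{BS} A. Boutet de Monvel and D. Shepelsky, A Riemann--Hilbert approach for the Degasperis--Procesi equation, Nonlinearity {\bf 26} (2013), 2081--2107.

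\bibitem{Br} L. Brandolese, Local-in-space criteria for blowup in shallow water and dispersive rod equations, Comm. Math. Phys. {\bf 330} (2014), 401--414.

\bibitem{CS} M. Chen and M. Shan, Endpoint well-posedness for the Boussinesq equation, arXiv:2610.34793.

\bibitem{DHH} A. Degasperis, D. D. Holm and A. N. W. Hone, A new integrable equation with peakon solutions, Theoret. and Math. Phys. {\bf 133} (2002), 1463--1474.

\bibitem{DP} A. Degasperis and M. Procesi, Asymptotic integrability, in: Symmetry and Perturbation Theory, World Scientific, 1999, 23--37.

\bibitem{ET} J. Eckhardt and G. Teschl, On the isospectral problem of the dispersionless Camassa--Holm equation, Adv. Math. {\bf 235} (2013), 469--495.

\bibitem{GLM} F. Gesztesy, Y. Latushkin and K. A. Makarov, Evans functions, Jost functions, and Fredholm determinants, Arch. Ration. Mech. Anal. {\bf 186} (2007), 361--421.

\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, Comm. Pure Appl. Math. {\bf 18} (1965), 697--715.

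\bibitem{HS} D. D. Holm and M. F. Staley, Wave structure and nonlinear balances in a family of evolutionary PDEs, SIAM J. Appl. Dyn. Syst. {\bf 2} (2003), 323--380.

\bibitem{JNZ} Z. Jiang, L. Ni and Y. Zhou, Wave breaking of the Camassa--Holm equation, J. Nonlinear Sci. {\bf 22} (2012), 235--245.

\bibitem{KV} R. Killip and M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, Ann. of Math. {\bf 190} (2019), 249--305.

\bibitem{LY} Y. Liu and Z. Yin, Global existence and blow-up phenomena for the Degasperis--Procesi equation, Comm. Math. Phys. {\bf 267} (2006), 801--820.

\bibitem{LS} H. Lundmark and J. Szmigielski, Degasperis--Procesi peakons and the discrete cubic string, Int. Math. Res. Pap. (2005), no.~2, 53--116.

\bibitem{M1} H. P. McKean, Breakdown of a shallow water equation, Asian J. Math. {\bf 2} (1998), 867--874.

\bibitem{M2} H. P. McKean, Fredholm determinants and the Camassa--Holm hierarchy, Comm. Pure Appl. Math. {\bf 56} (2003), 638--680.

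\bibitem{Mo} L. Molinet, A rigidity result for the Holm--Staley $b$-family of equations with application to the asymptotic stability of the Degasperis--Procesi peakon, Nonlinear Anal. Real World Appl. {\bf 50} (2019), 675--705.

\bibitem{OY} J. \"Ostensson and D. R. Yafaev, A trace formula for differential operators of arbitrary order, Oper. Theory Adv. Appl. {\bf 218}, Birkh\"auser, 2012, 541--570.

\bibitem{SZ} J. Szmigielski and L. Zhou, Colliding peakons and the formation of shocks in the Degasperis--Procesi equation, Proc. R. Soc. A {\bf 469} (2013), 20130379.

\bibitem{Y} Z. Yin, On the Cauchy problem for an integrable equation with peakon solutions, Illinois J. Math. {\bf 47} (2003), 649--666.

\bibitem{Z} Y. Zhou, Blow-up phenomenon for the integrable Degasperis--Procesi equation, Phys. Lett. A {\bf 328} (2004), 157--162.

\end{thebibliography}

\end{document}
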